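\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tta}{\tilde\tau}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Limit dynamics of a small rigid body in a planar viscous incompressible fluid}
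\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rigid body of diameter $\e$ and mass $m^\e$ moves freely in a 2D Navier-Stokes fluid. We determine its trajectory in the limit $\e\to0$, for any shape, any mass and any initial data of bounded energy.

The answer depends on $\tau=\lim m^\e|\log\e|/(4\pi\nu)$. The body follows the flow of the limit Leray solution $u$ if $\tau=0$, it obeys the drag law $\tau X''=u(t,X)-X'$ if $0<\tau<\infty$, and it moves in a straight line if $\tau=\infty$. The data are only assumed to converge weakly in $L^2$. The proof combines a truncated Stokeslet with a relative energy estimate started at a small positive time.
\end{abstract}

\section{Introduction}

This paper deals with a free rigid body in a viscous fluid, in the limit where the body reduces to a point. The fluid is known not to feel such a body, and our question is where the point goes. We begin with the equations.

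\subsection{The fluid-solid system}

For $\e\in(0,1)$, let $\cS_0^\e$ be the closure of a smooth, bounded, simply connected domain of $\R^2$ \emph{of diameter $\e$}. It carries a density which is bounded above and below by positive constants, with mass $m^\e$, moment of inertia $J^\e$ and center of mass $h_0$. Nothing is assumed to be uniform in $\e$. With $Q_\theta$ the rotation of angle $\theta$, the body and the fluid occupy
\[
\cS^\e(t)=h^\e(t)+Q_{\theta^\e(t)}(\cS^\e_0-h_0),\qquad \cF^\e(t)=\R^2\setminus\cS^\e(t).
\]
We set $\ell^\e=(h^\e)'$, $\omega^\e=(\theta^\e)'$ and $x^\perp=(-x_2,x_1)$. The fluid has density $1$ and viscosity $\nu>0$, and it is at rest at infinity. The system is
\begin{align}
\partial_tu^\e+(u^\e\cdot\nabla)u^\e-\div\sigma(u^\e,p^\e)=0,\quad \div u^\e=0&\qquad\text{in }\cF^\e(t),\label{sys1}\\
u^\e=\ell^\e+\omega^\e(x-h^\e)^\perp&\qquad\text{on }\partial\cS^\e(t),\label{sys2}\\
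m^\e(\ell^\e)'=-\int_{\partial\cS^\e(t)}\sigma(u^\e,p^\e)n,\quad
J^\e(\omega^\e)'&=-\int_{\partial\cS^\e(t)}(x-h^\e)^\perp\cdot\sigma(u^\e,p^\e)n,\label{sys3}
\end{align}
where $\sigma(u,p)=2\nu D(u)-pI_2$, $D(u)$ is the symmetric part of $\nabla u$, and $n$ points out of the fluid.

Formula \eqref{sys2} extends $u^\e$ to the body. We write $\rho^\e(t,x)$ for the density of the whole system, and
\[
\cV^\e(t)=\{\varphi\in H^1(\R^2)\ ;\ \div\varphi=0,\ D(\varphi)=0\text{ in }\cS^\e(t)\}.
\]
The initial conditions are $h^\e(0)=h_0$, $\theta^\e(0)=0$, and a divergence free field $u_0^\e\in L^2(\R^2)$ which equals $\ell_0^\e+\omega_0^\e(x-h_0)^\perp$ in $\cS^\e_0$.

\begin{Definition}\label{def}
A weak solution of \eqref{sys1}--\eqref{sys3} is a triple $(u^\e,h^\e,\theta^\e)$ with the following properties for every $T>0$. The functions $h^\e,\theta^\e$ belong to $W^{1,\infty}(0,T)$. The field $u^\e\in L^\infty(0,T;L^2(\R^2))\cap L^2(0,T;H^1(\R^2))$ is divergence free and is given by \eqref{sys2} in $\cS^\e(t)$. We have
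\begin{equation}\label{weak}
-\int_0^T\!\!\int_{\R^2}\rho^\e u^\e\cdot\big(\partial_t\varphi+(u^\e\cdot\nabla)\varphi\big)+\nu\int_0^T\!\!\int_{\R^2}\nabla u^\e:\nabla\varphi=\int_{\R^2}\rho_0^\e u_0^\e\cdot\varphi(0)
\end{equation}
for all $\varphi\in H^1((0,T)\times\R^2)$ such that $\varphi(T)=0$ and $\varphi(t)\in\cV^\e(t)$ for a.e.\ $t$. Finally,
\begin{equation}\label{enineq}
\int_{\R^2}\rho^\e|u^\e|^2(t)+2\nu\int_0^t\!\!\int_{\R^2}|\nabla u^\e|^2\leq\int_{\R^2}\rho_0^\e|u_0^\e|^2\qquad\text{for a.e. }t.
\end{equation}
\end{Definition}

Here we used that $2\int D(v):D(w)=\int\nabla v:\nabla w$ for divergence free fields of $H^1(\R^2)$. For the existence of weak solutions, see \cite{TT}, \cite[Theorem 1]{HI} and the references there. Our results apply to every weak solution.

\subsection{Tracer, inertial and ballistic particles in the whole plane}

A small fixed obstacle has no effect on a planar viscous flow of finite energy \cite{ILN}. For a moving disk of fixed density, Lacave and Takahashi \cite{LT} proved that $u^\e$ converges to the Leray solution in $\R^2$, provided that the initial energy is small. They also obtained the compactness of $h^\e$, but did not identify its limit. The convergence of the fluid has since been extended to large data and general shapes, by He and Iftimie \cite{HI} when $m^\e/\e^2\to\infty$, and by Feireisl, Roy and Zarnescu \cite{FRZ} for bounded densities and many bodies. These two works do not describe the trajectory.

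That the limit point should follow the fluid was stated by Dashti and Robinson \cite{DR11} for a non-rotating disk; see \cite{LT} for a gap in the underlying $H^2$ estimates. Bravin and Ne\v{c}asov\'a \cite{BN2} proved it by a relative energy method, and Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} recently treated large clouds of balls. In dimension two, both results require a smooth limit flow, masses bounded by a positive power of $\e$, and well-prepared data, which converge in $L^2$ at a polynomial rate. At the other end of the scale, the body moves in a straight line if $m^\e\geq c>0$ \cite{BN1}. To our knowledge, the trajectory was unknown for the weakly convergent data of \cite{LT}, even small ones, and for the masses lying between these two ranges.

We settle both questions. The only hypotheses are
\begin{equation}\label{H}
\int_{\R^2}\rho_0^\e|u_0^\e|^2\leq E,\qquad \mathbf 1_{\cF^\e(0)}u_0^\e\rightharpoonup u_0\quad\text{in }L^2(\R^2),
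\end{equation}
where $E$ is arbitrary. The limit $u_0$ is divergence free, since $\div u_0$ belongs to $H^{-1}(\R^2)$ and is supported in $\{h_0\}$. The relevant parameter is the relaxation time
\begin{equation}\label{tau}
\tau^\e:=\frac{m^\e|\log\e|}{4\pi\nu}.
\end{equation}

\begin{Theorem}\label{main}
Let $(u^\e,h^\e,\theta^\e)$ be weak solutions whose data satisfy \eqref{H}, and let $u$ be the Leray solution of the Navier-Stokes equations in $\R^2$ with initial value $u_0$. Let $T>0$. As $\e\to0$,
\begin{equation}\label{fluid}
\begin{gathered}
u^\e\to u\quad\text{weakly in }L^2(0,T;H^1(\R^2))\text{ and strongly in }L^2(0,T;L^2_{\rm loc}(\R^2)),\\
\mathbf 1_{\cF^\e(t)}u^\e\overset{*}{\rightharpoonup}u\quad\text{in }L^\infty(0,T;L^2(\R^2)),
\end{gathered}
\end{equation}
and the body behaves as follows.
\begin{enumerate}
\item[(i)] \emph{Tracer.} If $\tau^\e\to0$ and $\tau^\e\ell_0^\e\to d\in\R^2$, then for all $q\in[1,2)$ and $t_1\in(0,T)$,
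\[
h^\e+e^{-t/\tau^\e}\tau^\e\ell_0^\e\to X\quad\text{in }W^{1,q}(0,T),\qquad h^\e\to X\quad\text{in }H^1(t_1,T),
\]
where $X$ is the unique solution of
\[
X'=u(t,X),\qquad X(0)=h_0+d.
\]
\item[(ii)] \emph{Inertial particle.} If $\tau^\e\to\tau\in(0,\infty)$ and $\ell_0^\e\to\ell_0$, then $h^\e\to X$ in $W^{1,\infty}(0,T)$, where $X$ is the unique solution of
\[
\tau X''=u(t,X)-X',\qquad X(0)=h_0,\quad X'(0)=\ell_0.
\]
\item[(iii)] \emph{Ballistic particle.} If $\tau^\e\to\infty$ and $\ell_0^\e\to\ell_0$, then $h^\e\to h_0+t\ell_0$ in $W^{1,\infty}(0,T)$.
\item[(iv)] \emph{Escape.} If $\min(\tau^\e,1)|\ell_0^\e|\to\infty$, then $|h^\e(t)|\to\infty$ for every $t>0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The list is exhaustive: every sequence of solutions with bounded energy and $\e\to0$ has a subsequence which satisfies \eqref{H} and falls into one of the four cases. In particular the threshold $m^\e\sim1/|\log\e|$ is sharp. The restriction $q<2$ is sharp too, see Section~\ref{sec:long}.

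In the setting of \cite{LT} we are in case (i) with $d=0$. The disk then follows a fluid trajectory, whatever the size of the data, and we show in Section~\ref{sec:spin} that it spins at half the vorticity.

The convergence \eqref{fluid} is essentially contained in \cite{HI,FRZ}. We include a short proof because our hypotheses are slightly weaker. The new part of the theorem is (i)--(iv).
\end{Remark}

The energy only bounds $\ell^\e$ in $L^2(0,T)$ by $C|\log\e|^{1/2}$. We remove this loss in two steps. First we test the equations with a truncated Stokeslet. This gives a relaxation equation for $\ell^\e$, driven by an average of $u^\e$ at a scale much larger than $\e$. Then we compare $u^\e$, not with its limit, but with the Navier-Stokes solution issued from $u^\e(t_0)$ at a small, well chosen time $t_0$. For this comparison the data are well prepared by construction, and the first step shows that the fluid has no time to move the body before $t_0$. The relative energy computation follows \cite{BN2}, and restarting from a time of finite enstrophy is an idea that goes back to Leray \cite{Leray}.

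The coefficient $4\pi\nu/|\log\e|$ is the leading term of the classical drag on a thin cylinder. Its independence of the shape is familiar from the homogenization of fixed obstacles \cite{Allaire}. In a perfect fluid the limit dynamics is different, and is driven by the circulation around the body \cite{GLS}.

\subsection{Plan of the paper}

Section~\ref{sec:ex} illustrates the theorem on three examples. Section~\ref{sec:est} contains the estimates, the main ones being the approximate drag law (Proposition~\ref{drag}) and the comparison with a restarted flow (Proposition~\ref{comp}). We pass to the limit in Section~\ref{sec:proof}. In the last section we treat the rotation of a disk, derive a consequence for the long-time behavior, and list what remains open.

\section{Examples of bodies and initial data}\label{sec:ex}

Throughout the paper, $\lambda:=|\log\e|$, and $\chi$ is a smooth radial function, equal to $1$ in $B(0,1)$ and supported in $B(0,2)$. We write $\nabla^\perp=(-\partial_2,\partial_1)$.

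\begin{Example}
The energy bound gives $|\ell_0^\e|\leq(E/m^\e)^{1/2}$, hence
\begin{equation}\label{layer}
\tau^\e|\ell_0^\e|\leq C\lambda\sqrt{m^\e},\qquad \|e^{-t/\tau^\e}\ell_0^\e\|_{L^q(0,T)}\leq C\lambda\,(m^\e)^{\frac1q-\frac12}.
\end{equation}
If $m^\e\lambda^2\to0$, we are therefore in case (i) with $d=0$, and $h^\e\to X$ uniformly on $[0,T]$. If the density is bounded, then $m^\e\leq C\e^2$ and $h^\e\to X$ in $W^{1,q}(0,T)$ for all $q<2$.
\end{Example}

\begin{Example}
A body thrown into a fluid at rest is described by
\[
u_0^\e=\nabla^\perp\Big(\chi\Big(\frac{x-h_0}\e\Big)\,\ell_0^\e\cdot(x-h_0)^\perp\Big),
\]
whose energy is at most $(m^\e+C\e^2)|\ell_0^\e|^2$. For $m^\e=4\pi\nu\tau/\lambda$ and $\ell_0^\e=\ell_0$, the limit trajectory is $h_0+\tau(1-e^{-t/\tau})\ell_0$. For $m^\e=\lambda^{-3/2}$ and $\ell_0^\e=d/\tau^\e$, the energy tends to zero, and yet the limit point jumps from $h_0$ to $h_0+d$ at $t=0$. So the shift $d$ in (i) does occur.
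\end{Example}

\begin{Example}
Let $a\in L^2(\R^2)$ be divergence free and vanish in $B(0,1)$, and let $\e\leq r_\e\to0$. Adding the eddy $r_\e^{-1}a((x-h_0)/r_\e)$ to $u_0^\e$ preserves \eqref{H} with the same $u_0$. Such data are not well prepared. The theorem shows that the eddy leaves the limit trajectory unchanged, whatever its energy and its scale.
\end{Example}

\section{Uniform estimates}\label{sec:est}

We fix $T>0$ and assume the energy bound in \eqref{H}. In this section we drop the superscript $\e$ from all the unknowns, so that $u$ stands for $u^\e$. Constants depend on $\nu,E,T$, and on fixed exponents, times or test functions, but never on the body. We always take $\e$ small enough. The norm of $L^q(\R^2)$ is written $\|\cdot\|_q$. Since $h(t)$ lies in the convex hull of the body, we have $\cS(t)\subset\overline{B(h(t),\e)}$ and $J\leq m\e^2$.

\subsection{Energy equality and first bounds}

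We need the energy balance from positive times. In bounded domains, see \cite{GS,Bravin}. We give a proof in our setting, with a change of variables of the type introduced in \cite{IW}.

\begin{Lemma}\label{energy}
After modification on a null set of times, $u$ and $\rho u$ belong to $C((0,\infty);L^2(\R^2))$, and
\begin{equation}\label{eneq}
\frac12\frac{d}{dt}\int\rho|u|^2+\nu\|\nabla u\|_2^2=0\qquad\text{in }\mathcal D'(0,\infty).
\end{equation}
\end{Lemma}

\begin{proof}
Here $\e$ is fixed. The field $\Xi=\ell+\omega\chi(x-h)(x-h)^\perp$ is divergence free, bounded with all its space derivatives, and equal to $u$ in the body. Its flow $Y(t,\cdot)$ preserves areas and carries $\cS_0$ rigidly onto $\cS(t)$. The map $\mathcal T_t\psi=(\nabla Y\psi)\circ Y^{-1}$ is an isomorphism of $L^2$, and from $\cV(0)$ onto $\cV(t)$, uniformly on $[0,T]$. Moreover $\varphi=\mathcal T_t\psi$ solves $\partial_t\varphi+(\Xi\cdot\nabla)\varphi=(\varphi\cdot\nabla)\Xi$.

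Let $\tilde u=\mathcal T_t^{-1}u$ and $N=\rho_0\nabla Y^{\sf T}\nabla Y$. This matrix is uniformly positive definite and Lipschitz in time. For $\psi\in\cV(0)$ and $\varphi=\mathcal T_t\psi$, \eqref{weak} gives
\[
\frac d{dt}\int N\tilde u\cdot\psi=\langle F,\psi\rangle:=\int\rho u\cdot\big[((u-\Xi)\cdot\nabla)\varphi+(\varphi\cdot\nabla)\Xi\big]-\nu\int\nabla u:\nabla\varphi .
\]
We have $\tilde u\in L^2(0,T;\cV(0))$, and $F\in L^2(0,T;\cV(0)')$ because $u\in L^4((0,T)\times\R^2)$.

Let the index $k$ denote a mollification in time. By Friedrichs' commutator lemma, $\partial_t(N\tilde u_k-(N\tilde u)_k)\to0$ in $L^2_{\rm loc}(0,T;L^2)$. Hence $\partial_t(N\tilde u_k)\to F$ in $L^2_{\rm loc}(0,T;\cV(0)')$. We use the identity
\[
\frac12\frac d{dt}\int Nv\cdot v=\int\partial_t(Nv)\cdot v-\frac12\int\partial_tN\,v\cdot v .
\]
With $v=\tilde u_k-\tilde u_j$, it shows that $(\tilde u_k)$ is a Cauchy sequence in $C(I;L^2)$ for every compact interval $I\subset(0,T)$. This gives the continuity. With $v=\tilde u_k$, it gives in the limit
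\[
\frac12\frac d{dt}\int\rho|u|^2=\langle F,\tilde u\rangle-\int\rho u\cdot(u\cdot\nabla)\Xi=\int\rho u\cdot((u-\Xi)\cdot\nabla)u-\nu\|\nabla u\|_2^2 .
\]
As $u-\Xi$ vanishes in the body, $\rho$ can be replaced by $1$ in the last integral, which is then zero.
\end{proof}

Consequently, for $0\leq s<t$ and $\varphi\in H^1((s,t)\times\R^2)$ with values in $\cV(\cdot)$,
\begin{equation}\label{weak2}
\Big[\int\rho u\cdot\varphi\Big]_s^t=\int_s^t\!\!\int\Big(\rho u\cdot\big(\partial_t\varphi+(u\cdot\nabla)\varphi\big)-\nu\nabla u:\nabla\varphi\Big),
\end{equation}
where $\rho u$ means $\rho_0u_0^\e$ at time $0$.

Fix a smooth radial function $\eta\geq0$ of integral $1$, supported in $\{1<|y|<2\}$. We set $\eta_r=r^{-2}\eta(\cdot/r)$ and
\[
\av{z}{r}=\int z(h(t)+y)\,\eta_r(y)\,dy .
\]

\begin{Lemma}\label{poinc}
For $z\in H^1(\R^2)$ and $r\leq1/2$,
\begin{equation}\label{P1}
\|z\|_2\leq C\big(\|z\|_{L^2(\cF(t))}+\e\|\nabla z\|_2\big),\qquad |\av zr|\leq C|\log r|^{1/2}\|z\|_{H^1}.
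\end{equation}
If moreover $z=\ell_z+\omega_z(x-h)^\perp$ in $\cS(t)$, then
\begin{equation}\label{P2}
|\ell_z-\av z\e|+\e|\omega_z|\leq C\|\nabla z\|_2,\qquad |\ell_z|\leq C\sqrt\lambda\,\|z\|_{H^1}.
\end{equation}
\end{Lemma}

\begin{proof}
Poincar\'e's inequality in $B(h,2\e)$ reads $\|z-\av z\e\|_{L^2(B(h,2\e))}\leq C\e\|\nabla z\|_2$. Since $\av z\e$ only involves fluid points, this gives the first bound. The second one follows from Plancherel's formula and $\int|\hat\eta(r\xi)|^2(1+|\xi|^2)^{-1}d\xi\leq C|\log r|$.

Let $z_S$ be the rigid field and let $c\in\cS(t)$. The body has a connected interior and diameter $\e$, so every circle $\Gamma_r=\partial B(c,r)$ with $r<\e/4$ meets its interior. For a.e.\ such $r$ and all $x\in\Gamma_r$, we thus have
\[
|z(x)-z_S(c)|\leq r|\omega_z|+\int_{\Gamma_r}|\nabla z| .
\]
Averaging over $B(c,\e/4)\subset B(h,2\e)$ and using Poincar\'e's inequality, we get
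\[
|z_S(c)-\av z\e|\leq\frac\e4|\omega_z|+C\|\nabla z\|_2 .
\]
Apply this to two points $c,c'$ of the body at distance $\e$. As $|z_S(c)-z_S(c')|=\e|\omega_z|$, we find $\e|\omega_z|\leq C\|\nabla z\|_2$. Since $|\ell_z-z_S(c)|\leq\e|\omega_z|$, \eqref{P2} follows.
\end{proof}

Together with \eqref{enineq}, this lemma yields
\begin{equation}\label{first}
\sup_t\|u\|_{L^2(\cF(t))}+\|u\|_{L^2(0,T;H^1)}\leq C,\qquad\|\ell\|_{L^2(0,T)}\leq C\sqrt\lambda .
\end{equation}

\subsection{Estimates for the flow without body}

The following facts are classical. We recall the argument because the uniformity of the constants matters.

\begin{Lemma}\label{NS}
Let $U$ be a Leray solution in $\R^2$ with $\|U(0)\|_2\leq K$. It is smooth for $t>0$, and, with $C=C(K,\nu)$,
\begin{equation}\label{smooth}
t^{1/2}\big(\|U\|_\infty+\|\nabla U\|_2\big)+t\|\nabla U\|_\infty+t^{3/2}\big(\|\nabla^2U\|_\infty+\|\partial_tU\|_\infty\big)\leq C .
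\end{equation}
Moreover $t\|\nabla U(t)\|_\infty\to0$ as $t\to0$. If $U(0)\in H^1$, then $\|U(t)-U(0)\|_2\leq C\sqrt t\,\|\nabla U(0)\|_2$.
\end{Lemma}

\begin{proof}
Let $y_k=\|\nabla^kU\|_2^2$, so that $2\nu\int_0^\infty y_1\leq K^2$. The energy estimate for $\nabla^kU$ and the Gagliardo-Nirenberg inequalities give $y_k'+\nu y_{k+1}\leq C_ky_1y_k$ for $k\geq1$. Multiplying by $t^k$, we obtain by Gronwall's lemma and induction
\[
t^ky_k(t)+\nu\int_0^ts^ky_{k+1}\,ds\leq C(k,K,\nu)\int_0^ty_1\,ds .
\]
The inequality $\|v\|_\infty^2\leq C\|v\|_2\|\nabla^2v\|_2$ and the equation then give \eqref{smooth} and the limit as $t\to0$. For $H^1$ data, the case $k=1$ without weight gives $\sup y_1+\int_0^\infty y_2\leq Cy_1(0)$. By the equation, $\|\partial_tU\|_{L^2(\R_+\times\R^2)}\leq C\|\nabla U(0)\|_2$, and the last claim follows.
\end{proof}

With the convention $e^{-t/0}=0$ for all $t\geq0$, the limit equations in (i) and (ii) are both understood in the form
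\begin{equation}\label{limit}
X(t)=h_0+(1-e^{-t/\tau})d+\int_0^t\big(1-e^{-(t-s)/\tau}\big)U(s,X(s))\,ds,
\end{equation}
where $d=\tau\ell_0$ in case (ii). For $\tau=0$, the next lemma is due to Chemin and Lerner \cite{CL}; see also \cite{DR09}, whose approach is close to ours.

\begin{Lemma}\label{uniq}
If $U$ is a Leray solution and $\tau\in[0,\infty)$, then \eqref{limit} has at most one solution in $C([0,T])$.
\end{Lemma}

\begin{proof}
Given two solutions, let $Z(t)=\int_0^t|U(s,X_1)-U(s,X_2)|\,ds$. Then $|X_1-X_2|\leq Z\leq C\sqrt t$ and $Z'\leq\|\nabla U\|_\infty Z$. For small $t$ we have $\|\nabla U\|_\infty\leq1/(4t)$, so $t^{-1/4}Z$ is nonincreasing. As it tends to $0$ at $t=0$, $Z$ vanishes for small $t$, and then on $[0,T]$ by Gronwall's lemma.
\end{proof}

\subsection{Modified test functions}

The first construction makes a field constant near the body. It is a version of the restriction operators of \cite{FRZ,BN2}, written with a stream function.

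\begin{Lemma}\label{flat}
Let $U$ be a smooth divergence free field with $|U|+|\nabla U|+|\partial_tU|\leq M$. There is a divergence free field $w$, supported in $B(h(t),2\e)$, such that $U-w=U(t,h(t))$ in $B(h(t),\e)$ and
\[
|w|\leq C\e M,\qquad|\nabla w|\leq CM,\qquad|\partial_tw|\leq CM(1+|\ell|).
\]
\end{Lemma}

\begin{proof}
Let $\psi(t,y)=\int_0^1\big(U(t,h+sy)-U(t,h)\big)\cdot y^\perp ds$, so that $\nabla^\perp\psi=U(t,h+y)-U(t,h)$. For $|y|\leq2\e$ we have $|\nabla^j\psi|\leq CM\e^{2-j}$ for $j\leq2$, and $|\nabla^j\partial_t\psi|\leq CM(1+|\ell|)\e^{1-j}$ for $j\leq1$. It suffices to take $w(t,x)=\nabla^\perp\big(\chi(\cdot/\e)\psi\big)(t,x-h(t))$.
\end{proof}

The second construction is the truncated Stokeslet.

\begin{Lemma}\label{stokeslet}
For $2\e\leq R\leq1$, there is a matrix field $G_R\in\bigcap_kH^k(\R^2)$, with divergence free columns, such that
\begin{gather}
G_R=\frac{\log(R/\e)}{4\pi}I_2\quad\text{in }B(0,\e),\label{G1}\\
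\|G_R\|_2\leq CR,\qquad\|\nabla G_R\|_{4/3}\leq CR^{1/2},\qquad\|\nabla G_R\|_2\leq C\sqrt\lambda,\label{G2}
\end{gather}
and, for every $a\in\R^2$ and every divergence free $z\in H^1(\R^2)$,
\begin{equation}\label{G3}
\int\nabla\big(G_R(x-h)a\big):\nabla z=a\cdot\big(\av z\e-\av zR\big).
\end{equation}
\end{Lemma}

\begin{proof}
Let $g=-\frac1{2\pi}\log|\cdot|*(\eta_\e-\eta_R)$, so that $-\Delta g=\eta_\e-\eta_R$. This function is smooth and radial. It equals $\frac1{2\pi}\log(R/\e)$ in $B(0,\e)$, vanishes outside $B(0,2R)$, and satisfies $|\nabla g|\leq1/(2\pi|y|)$. Hence $g$ obeys the bounds \eqref{G2}.

Set $G_Ra=\mathbb P(ga)$, where $\mathbb P$ is the Leray projector of $\R^2$. It commutes with derivatives and is bounded on $L^2$ and $L^{4/3}$, which gives \eqref{G2}. It is self-adjoint, which gives \eqref{G3}. Finally, $G_Ra=ga-\nabla(a\cdot\nabla\pi_g)$, where $\pi_g$ is a smooth radial solution of $\Delta\pi_g=g$. In $B(0,\e)$ we have $\pi_g=g(0)|y|^2/4+\text{const}$, so that $G_Ra=g(0)a/2$ there.
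\end{proof}

\subsection{An approximate drag law}

We introduce three small parameters:
\begin{equation}\label{param}
\kappa=\min\big\{\max\{m,e^{-\sqrt\lambda}\},\lambda^{-1/2}\big\},\qquad R=\kappa^2,\qquad\delta=\kappa^{1/7}.
\end{equation}
They tend to zero, but more slowly than any power of $\e$. We then define
\begin{equation}\label{deff}
\begin{aligned}
&\tta=\frac{m\log(R/\e)}{4\pi\nu},&&f=\av uR+\ell-\av u\e&&\text{if }m\geq e^{-\sqrt\lambda},\\
&\tta=0,&&f=\ell&&\text{if }m<e^{-\sqrt\lambda}.
\end{aligned}
\end{equation}
In the first case,
\begin{equation}\label{tautau}
(1-2\lambda^{-1/2})\,\tau^\e\leq\tta\leq\tau^\e .
\end{equation}
For $\tau>0$, let $K_\tau f(t)=\tau^{-1}\int_0^te^{-(t-s)/\tau}f(s)\,ds$, and let $K_0f=f$. These operators have norm at most $1$ on every $L^q(0,T)$.

\begin{Proposition}\label{drag}
We have $\|f\|_{L^2(0,T)}\leq C|\log\kappa|$ and
\begin{equation}\label{rep}
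\big\|\ell-e^{-t/\tta}\ell_0^\e-K_{\tta}f\big\|_{L^\infty(0,T)}\leq C\lambda^{-1/2}.
\end{equation}
\end{Proposition}

\begin{proof}
If $m<e^{-\sqrt\lambda}$, then $|\log\kappa|=\sqrt\lambda$ and the statement reduces to \eqref{first}. Assume that $m\geq e^{-\sqrt\lambda}$, so that $m\geq\kappa$. The bound on $f$ follows from Lemma~\ref{poinc} and \eqref{first}.

Take $\varphi=G_R(x-h(t))a$ in \eqref{weak2}. By \eqref{G1}, $\varphi$ is constant in the body and $\int_{\cS(t)}\rho u\cdot\varphi=\nu\tta\,\ell\cdot a$. Using \eqref{G3} and $\av u\e-\av uR=\ell-f$, we obtain
\begin{equation}\label{ode}
\tta\,\ell(t)+\int_0^t\ell=\tta\,\ell_0^\e+\int_0^tf+b(t),
\end{equation}
where
\[
\nu\,b(t)\cdot a=-\Big[\int_{\cF}u\cdot\varphi\Big]_0^t+\int_0^t\!\!\int_{\cF}u\cdot((u-\ell)\cdot\nabla)\varphi .
\]
By \eqref{G2} and \eqref{first},
\[
|b(t)|\leq CR+CR^{1/2}\int_0^T\big(\|u\|_8^2+|\ell|\,\|u\|_4\big)\leq C\kappa\sqrt\lambda .
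\]
Now \eqref{ode} is a linear differential equation for $\int_0^t\ell$. Solving it, we find
\[
\ell=e^{-t/\tta}\ell_0^\e+K_{\tta}f+\frac{b-K_{\tta}b}{\tta}.
\]
Since $\tta\geq c\,m\lambda\geq c\,\kappa\lambda$, the last term is at most $C\lambda^{-1/2}$.
\end{proof}

\subsection{Uniform estimate on the solid velocity}

It remains to remove the factor $|\log\kappa|$ and to identify $f$. We set
\[
P=\min(\tau^\e,1)\,|\ell_0^\e| .
\]

\begin{Proposition}\label{comp}
Assume that $m\leq\lambda^{-1/2}$. There are a time $t_*\in(0,2\delta)$ and a Leray solution $U$ on $[t_*,\infty)\times\R^2$, with $\|U(t_*)\|_2\leq C$, such that
\begin{equation}\label{compest}
\|u-U\|_{L^2(2\delta,T;H^1)}+\|f-U(\cdot,h)\|_{L^2(2\delta,T)}\leq C\delta^{1/3}(1+P).
\end{equation}
\end{Proposition}

\begin{proof}
Note that $m\leq\kappa=\delta^7$ and $\e\sqrt\lambda\leq\delta^7$.

\medskip
\emph{Step 1: the restart.} Let $A=1+\|\ell\|_{L^2(\delta,T)}$. For $t\geq\delta$ we have $e^{-t/\tta}\leq\min(1,\tta/\delta)$, so Proposition~\ref{drag} gives
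\begin{equation}\label{A}
A\leq C\big(|\log\kappa|+P/\delta\big)\leq C\delta^{-1}(1+P).
\end{equation}
By \eqref{first}, we can choose $t_0\in(\delta,2\delta)$ at which $u$ is divergence free, is given by \eqref{sys2} in the body, and satisfies
\begin{equation}\label{t0}
\|u(t_0)\|_{H^1}^2+A^{-2}|\ell(t_0)|^2\leq C/\delta .
\end{equation}
Then $\|u(t_0)\|_2\leq C$ by \eqref{P1}. Let $t_*=t_0-\delta^2$, and let $U$ be the Leray solution with $U(t_*)=u(t_0)$. Lemma~\ref{NS} gives
\begin{equation}\label{U0}
\|U(t_0)-u(t_0)\|_2^2\leq C\delta,
\end{equation}
and, for $t\geq t_0$,
\[
\|U\|_\infty+\|\nabla U\|_2\leq C\delta^{-1},\qquad|U|+|\nabla U|+|\partial_tU|\leq M:=C\delta^{-3}.
\]
With the field $w$ of Lemma~\ref{flat}, we set on $[t_0,T]$
\[
W=U-w,\qquad v(t)=U(t,h(t)),\qquad z=u-W .
\]
Thus $W=v$ in $B(h,\e)$, and $z=\ell-v+\omega(x-h)^\perp$ in the body. Moreover
\begin{equation}\label{crude}
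|v|\leq C\delta^{-1},\qquad|v'|\leq CM(1+|\ell|),\qquad\|w\|_{H^1}\leq C\e M,\qquad\|z\|_{L^2(t_0,T;H^1)}\leq C .
\end{equation}

\medskip
\emph{Step 2: the relative energy identity.} Let $\mathcal E=\frac12\int\rho|z|^2$. Since $W$ is constant in space in the body,
\[
\frac12\frac d{dt}\int\rho|W|^2=\frac12\frac d{dt}\Big(\|W\|_2^2+(m-|\cS_0|)|v|^2\Big)=\int\rho W\cdot\big(\partial_tW+(u\cdot\nabla)W\big).
\]
We add \eqref{eneq} and subtract \eqref{weak2} with $\varphi=W$. This gives
\[
\mathcal E'+\nu\|\nabla z\|_2^2=-\nu\int\nabla W:\nabla z-\int_{\cF}z\cdot\big(\partial_tW+(u\cdot\nabla)W\big)-mv'\cdot(\ell-v).
\]
The equation for $U$, tested with $z$, reads $\int z\cdot(\partial_tU+(U\cdot\nabla)U)+\nu\int\nabla U:\nabla z=0$. Adding it to the right-hand side, we obtain
\begin{equation}\label{rel}
\mathcal E'+\nu\|\nabla z\|_2^2=-\int z\cdot(z\cdot\nabla)U+\nu\int\nabla w:\nabla z+\int z\cdot I-mv'\cdot(\ell-v),
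\end{equation}
where
\[
I=\partial_tU+((U+z)\cdot\nabla)U-\mathbf 1_{\cF}\big(\partial_tW+(u\cdot\nabla)W\big).
\]

\medskip
\emph{Step 3: estimate of the relative energy.} By Ladyzhenskaya's inequality, \eqref{P1} and $\e\|\nabla U\|_2\leq C\e/\delta\to0$,
\[
\Big|\int z\cdot(z\cdot\nabla)U\Big|\leq C\|\nabla U\|_2\big(\mathcal E^{1/2}+\e\|\nabla z\|_2\big)\|\nabla z\|_2\leq\frac\nu2\|\nabla z\|_2^2+C\|\nabla U\|_2^2\,\mathcal E .
\]
The field $I$ vanishes outside $B(h,2\e)$, and $|I|\leq CM^2(1+|\ell|+|u|)$. Hence $\|I\|_{4/3}\leq C\e M^2(1+|\ell|+\|u\|_4)$. With \eqref{first} and \eqref{crude}, we get
\[
\int_{t_0}^T\Big(\Big|\int\nabla w:\nabla z\Big|+\Big|\int z\cdot I\Big|\Big)\leq C\e\sqrt\lambda\,M^2\leq C\delta .
\]
For the last term of \eqref{rel},
\[
m\int_{t_0}^T|v'|\,|\ell-v|\leq Cm\delta^{-3}\int_{t_0}^T(1+|\ell|)(|\ell|+\delta^{-1})\leq Cm\delta^{-4}A^2 .
\]
At time $t_0$ we have $J\omega^2\leq m\e^2\omega^2\leq Cm/\delta$ by \eqref{P2} and \eqref{t0}. Using also \eqref{U0}, we find
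\[
2\mathcal E(t_0)=\|z(t_0)\|_{L^2(\cF(t_0))}^2+m|\ell(t_0)-v(t_0)|^2+J\omega(t_0)^2\leq C\delta+Cm\delta^{-4}A^2 .
\]
By \eqref{A}, $m\delta^{-4}A^2\leq C\delta(1+P)^2$. Since $\int_{t_0}^T\|\nabla U\|_2^2\leq C$, Gronwall's lemma and \eqref{P1} lead to
\begin{equation}\label{zsmall}
\|z\|_{L^2(t_0,T;H^1)}\leq C\delta^{1/2}(1+P).
\end{equation}
As $u-U=z-w$, this proves the first half of \eqref{compest}.

\medskip
\emph{Step 4: identification of $f$.} If $m<e^{-\sqrt\lambda}$, then $f-v=\ell-v$, and \eqref{P2} gives
\[
|f-v|\leq C\sqrt\lambda\,\|z\|_{H^1}=C|\log\kappa|\,\|z\|_{H^1}.
\]
Otherwise we write
\[
f-v=\av zR+\big(\ell-v-\av z\e\big)+\big(\av WR-\av W\e\big).
\]
By Lemma~\ref{poinc} and $|\nabla W|\leq CM$, this is bounded by $C|\log\kappa|\,\|z\|_{H^1}+CRM$, and $RM\leq C\delta^{11}$. In both cases we conclude by \eqref{zsmall}, because $\delta^{1/2}|\log\kappa|\leq C\delta^{1/3}$.
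\end{proof}

For $t\geq4\delta$ we have $t-t_*\geq t/2$, so $U$ satisfies \eqref{smooth} there with a uniform constant. On $(0,4\delta)$, H\"older's inequality gives $\|f\|_{L^q(0,4\delta)}\leq C\delta^{\frac1q-\frac12}|\log\kappa|$, which tends to zero if $q<2$. Therefore, if $m\leq\lambda^{-1/2}$ and $1\leq q<2$,
\begin{equation}\label{fLq}
\big\|f-\mathbf 1_{t>4\delta}\,U(\cdot,h)\big\|_{L^q(0,T)}\leq o(1)(1+P),\qquad\|f\|_{L^q(0,T)}\leq C+o(1)P .
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

We restore the superscripts $\e$. From now on $u$ is the Leray solution issued from $u_0$.

\subsection{Convergence of the fluid velocity}

As in \cite{HI}, we use a logarithmic cutoff which follows the body. Let $\varphi\in C_c^\infty(\R^2)$ be divergence free, let $w$ be given by Lemma~\ref{flat} for $U=\varphi$, and set
\[
\xi=w+\frac{8\pi}\lambda\,G_{\sqrt\e}(x-h^\e)\,\varphi(h^\e).
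\]
By \eqref{G1}, $\varphi-\xi$ vanishes in $B(h^\e,\e)$. Let $\hat u^\e=\mathbf 1_{\cF^\e(t)}u^\e$. Lemma~\ref{flat} and \eqref{G2} give
\[
\|\xi\|_2\leq C\e^{1/2},\qquad\|\nabla\xi\|_2\leq C\lambda^{-1/2},\qquad\Big|\int\hat u^\e\cdot\partial_t\xi\Big|\leq C\e^{1/4}(1+|\ell^\e|)\|u^\e\|_{H^1}.
\]
Testing \eqref{weak2} with $\varphi-\xi$ and using \eqref{first}, we obtain, uniformly for $t\in[0,T]$,
\begin{equation}\label{approxNS}
\int\hat u^\e(t)\cdot\varphi=\int\hat u^\e(0)\cdot\varphi+\int_0^t\!\!\int\big(\hat u^\e\otimes\hat u^\e-\nu\nabla u^\e\big):\nabla\varphi+O(\lambda^{-1/2}).
\end{equation}
The time integral is bounded in $H^1(0,T)$, and $\hat u^\e$ is bounded in $L^\infty(0,T;L^2)$. By Ascoli's theorem and density, along a subsequence, $\mathbb P\hat u^\e(t)$ converges weakly in $L^2$ for every $t$, to some $\bar u(t)$. By dominated convergence, $\eta_r*\mathbb P\hat u^\e\to\eta_r*\bar u$ in $L^2(0,T;L^2_{\rm loc})$ for each $r>0$. On the other hand, in $L^2((0,T)\times\R^2)$,
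\[
\|u^\e-\mathbb P\hat u^\e\|\leq\|u^\e-\hat u^\e\|\leq C\e^{1/2},\qquad\|u^\e-\eta_r*u^\e\|\leq Cr .
\]
Hence $u^\e$ and $\hat u^\e$ converge to $\bar u$ in $L^2(0,T;L^2_{\rm loc})$, and $\bar u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. Passing to the limit in \eqref{approxNS}, we see that $\bar u$ is a weak solution of the Navier-Stokes equations with initial value $u_0$. Such a solution is unique in this class. So $\bar u=u$, and \eqref{fluid} holds for the whole family.

\subsection{Passing to the limit for light and critical masses}

We prove (i) and (ii) together. Let $\tau=\lim\tau^\e<\infty$ and $d=\lim\tau^\e\ell_0^\e$. Then $m^\e\leq C/\lambda$ and $P^\e$ is bounded, so Proposition~\ref{comp} applies. By \eqref{tautau}, or by \eqref{layer} when $\tta^\e=0$, we have $\tta^\e\to\tau$ and $\tta^\e\ell_0^\e\to d$.

The fields $U^\e$ are bounded in $W^{1,\infty}((t_1,T)\times\R^2)$ for each $t_1>0$. By \eqref{compest} and \eqref{fluid}, they converge to $u$ in $L^2(t_1,T;L^2_{\rm loc})$. Therefore
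\begin{equation}\label{Uconv}
U^\e\to u\quad\text{locally uniformly in }(0,T]\times\R^2 .
\end{equation}
Integrating \eqref{rep}, we get, uniformly on $[0,T]$,
\begin{equation}\label{hrep}
h^\e(t)=h_0+\big(1-e^{-t/\tta^\e}\big)\tta^\e\ell_0^\e+\int_0^tK_{\tta^\e}f^\e+o(1).
\end{equation}
By \eqref{fLq}, the integral is bounded in $W^{1,3/2}(0,T)$. Along a subsequence, $h^\e$ thus converges locally uniformly on $(0,T]$ to some $X\in C([0,T])$.

Let $V(t)=u(t,X(t))$. By \eqref{Uconv}, $U^\e(t,h^\e(t))\to V(t)$ locally uniformly on $(0,T]$, and $|U^\e|\leq Ct^{-1/2}$ for $t>4\delta$. With \eqref{fLq} and \eqref{compest}, we infer that
\begin{equation}\label{fconv}
f^\e\to V\quad\text{in }L^q(0,T)\text{ for }q<2,\text{ and in }L^2(t_1,T)\text{ for }t_1>0 .
\end{equation}
The contractions $K_{\tta^\e}$ converge strongly to $K_\tau$ on $L^q(0,T)$ for finite $q$; if $\tau=0$, they form an approximate identity. Hence
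\begin{equation}\label{Kconv}
K_{\tta^\e}f^\e\to K_\tau V\quad\text{in }L^q(0,T),\quad q<2 .
\end{equation}
Passing to the limit in \eqref{hrep}, we find that $X$ solves \eqref{limit} with $U=u$. By Lemma~\ref{uniq}, $X$ is unique and no extraction is needed. It remains to check the modes of convergence.

\medskip
In case (ii), $f^\e\to V$ in $L^1(0,T)$ and $\tta^\e\to\tau>0$, so the convergence \eqref{Kconv} is uniform. By \eqref{rep}, $\ell^\e\to e^{-t/\tau}\ell_0+K_\tau V=X'$ in $L^\infty(0,T)$.

\medskip
In case (i), \eqref{rep} and \eqref{Kconv} show that $\ell^\e-e^{-t/\tta^\e}\ell_0^\e\to V=X'$ in $L^q(0,T)$. We can replace $\tta^\e$ by $\tau^\e$. If $\tta^\e=0$, this follows from \eqref{layer}. Otherwise, \eqref{tautau} and $|\ell_0^\e|\leq C(\lambda/\tau^\e)^{1/2}$ give
\[
\big\|(e^{-t/\tta^\e}-e^{-t/\tau^\e})\ell_0^\e\big\|_{L^q(0,T)}\leq C\lambda^{-1/2}(\tau^\e)^{1/q}|\ell_0^\e|\leq C(\tau^\e)^{\frac1q-\frac12}\to0 .
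\]
Since $h_0+\tau^\e\ell_0^\e\to X(0)$, the convergence in $W^{1,q}(0,T)$ follows.

Finally, let $t_1>0$. On $(t_1,T)$, both $e^{-t/\tta^\e}\ell_0^\e$ and $K_{\tta^\e}(\mathbf 1_{t<t_1/2}f^\e)$ vanish if $\tta^\e=0$. Otherwise they are bounded by $C(\tta^\e)^{-1}e^{-t_1/(2\tta^\e)}$, which tends to zero. By \eqref{fconv}, $K_{\tta^\e}(\mathbf 1_{t>t_1/2}f^\e)\to V$ in $L^2(t_1,T)$. So $\ell^\e\to X'$ in $L^2(t_1,T)$.

\subsection{Heavy bodies and fast bodies}

If $m^\e>\lambda^{-1/2}$, then $\kappa=\lambda^{-1/2}$ and $\tta^\e\geq c\sqrt\lambda$. Proposition~\ref{drag} alone then gives
\begin{equation}\label{heavy}
\|K_{\tta^\e}f^\e\|_{L^\infty(0,T)}\leq\frac{\|f^\e\|_{L^1(0,T)}}{\tta^\e}\leq C\frac{\log\lambda}{\sqrt\lambda}\to0 .
\end{equation}

In case (iii), $P^\e$ is bounded and $\tta^\e\to\infty$. If $m^\e\leq\lambda^{-1/2}$, then $\|K_{\tta^\e}f^\e\|_{L^\infty}\leq C/\tta^\e$ by \eqref{fLq}, and otherwise \eqref{heavy} applies. By \eqref{rep}, $\ell^\e\to\ell_0$ in $L^\infty(0,T)$.

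In case (iv), $P^\e\to\infty$. By \eqref{layer}, $m^\e\geq e^{-\sqrt\lambda}$ for small $\e$, so \eqref{tautau} holds. For fixed $t\in(0,T]$, there is $c_t>0$ such that $s(1-e^{-t/s})\geq c_t\min(s,1)$ for all $s>0$. Formula \eqref{hrep}, together with \eqref{fLq} or \eqref{heavy}, yields
\[
|h^\e(t)-h_0|\geq\big(c_t-o(1)\big)P^\e-C\to\infty .
\]
As $T$ is arbitrary, Theorem~\ref{main} is proved. \qed

\section{Final remarks and comments}

\subsection{The angular velocity of a disk}\label{sec:spin}

In the setting of \cite{LT}, the last unknown also has a limit.

\begin{Proposition}
Assume \eqref{H}, and let the body be a disk whose density is a constant independent of $\e$. Let $X$ be the fluid trajectory issued from $h_0$. Then $\omega^\e\to\frac12\curl u(t,X(t))$ in $\mathcal D'(0,\infty)$.
\end{Proposition}

\begin{proof}
Here $\delta=e^{-\sqrt\lambda/7}$, $f^\e=\ell^\e$ and $P^\e\to0$. We work on an interval $(t_1,T)$ with $t_1>0$, and set $\zeta=u^\e-U^\e$. By \eqref{compest}, the norms of $\zeta$ in $L^2(t_1,T;H^1)$ and of $\ell^\e-U^\e(\cdot,h^\e)$ in $L^2(t_1,T)$ decay faster than any power of $\lambda$.

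Let $r=\lambda^{-2}$ and $B=B(0,\e/2)$. Let $\gamma$ be the compactly supported radial solution of $-\Delta\gamma=|B|^{-1}\mathbf 1_B-\eta_r$. The field $\phi=\nabla^\perp\gamma$ is a rigid rotation in $B$, is supported in $B(0,2r)$, and satisfies $|\phi|\leq C/|y|$ and $|\nabla\phi|\leq C/|y|^2$. We test with $\phi(y)$, where $y=x-h^\e$. Since $\int\nabla u^\e:\nabla\phi=\int\curl u^\e\,\Delta\gamma$, we get
\begin{equation}\label{rot}
\frac d{dt}\int\rho^\e u^\e\cdot\phi+\nu\big(\av{\curl u^\e}r-2\omega^\e\big)=\int\rho^\e u^\e\cdot((u^\e-\ell^\e)\cdot\nabla)\phi .
\end{equation}
The first integral is at most $Cr^{1/2}\|u^\e\|_4$, so it tends to zero in $L^2(t_1,T)$.

On the right-hand side, the first factor $u^\e$ can be replaced by $u^\e-\ell^\e$, because $\div(\rho^\e(u^\e-\ell^\e))=0$ for a homogeneous disk. The disk then gives no contribution, as $\nabla\phi$ is skew-symmetric there. We cover $\{\e/2<|y|<2r\}$ by $C\lambda$ dyadic annuli. On each of them, $\int|\zeta|^2|y|^{-2}\leq C\lambda\|\zeta\|_{H^1}^2$ by Poincar\'e's inequality and \eqref{P1}. The right-hand side of \eqref{rot} is thus bounded by
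\[
C\int_{\e/2<|y|<2r}\frac{|u^\e-\ell^\e|^2}{|y|^2}\leq C\Big(\lambda^2\|\zeta\|_{H^1}^2+r^2+\lambda|\ell^\e-U^\e(t,h^\e)|^2\Big),
\]
which tends to zero in $L^1(t_1,T)$.

Finally, $|\av{\curl u^\e}r-\curl U^\e(t,h^\e)|\leq Cr+C\|\nabla\zeta\|_2/r$. By \eqref{Uconv} and the bound on $\nabla^2U^\e$ in \eqref{smooth}, $\curl U^\e(t,h^\e)\to\curl u(t,X)$ uniformly on $(t_1,T)$.
\end{proof}

\subsection{Long-time behavior of a body of arbitrary shape}\label{sec:long}

The proof in \cite{LT} deduces the small body limit from the long-time estimates of \cite{EHL} by scaling. We can argue in the opposite direction. Sharper results are available for a disk \cite{EHL,FH}, but the following one holds for every shape and all data of finite energy.

\begin{Corollary}
For every weak solution with a fixed body, as $t\to\infty$,
\[
\int_t^{2t}|h'(s)|^2\,ds\to0\qquad\text{and}\qquad\int_0^t|h'(s)|\,ds=o(\sqrt t).
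\]
\end{Corollary}

\begin{proof}
After a scaling and a translation, the diameter is $1$ and $h_0=0$. If $(v,h,\theta)$ is the solution, set
\[
u^\e(t,x)=\e^{-1}v(t/\e^2,x/\e),\qquad h^\e(t)=\e h(t/\e^2),\qquad\theta^\e(t)=\theta(t/\e^2).
\]
These are weak solutions with the same energy, with $m^\e=\e^2m$ and $u_0^\e\rightharpoonup0$. Case (i) applies with $d=0$ and $X=0$. Hence $\ell^\e\to0$ in $L^2(1,2)$ and in $L^1(0,1)$, which is the claim for $t=\e^{-2}$.
\end{proof}

The same family shows that $q=2$ is not allowed in (i). Indeed, $\tau^\e/\e^2\to\infty$, so Fatou's lemma gives
\[
\liminf_{\e\to0}\|\ell^\e-e^{-t/\tau^\e}\ell_0^\e\|_{L^2(0,T)}\geq\|h'-\ell_0\|_{L^2(0,\infty)},
\]
where $\ell_0$ is the initial velocity of the fixed body. If $\ell_0\neq0$, the right-hand side is positive by the corollary.

\subsection{Questions left open}

We have treated one body in the whole plane. Walls, several bodies, and the limit orientation of a body which is not a disk are not covered. The three dimensional case is not covered either. Our proof uses twice that the dimension is two: the loss in \eqref{first} is only logarithmic, and the restarted flow $U$ is smooth for all later times.

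\end{document}
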